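\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, fullpage}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\slp}{\mathrm{sl}}
\newcommand{\pr}[2]{\langle #1, #2 \rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Finiteness of the number of irreducible components\\ of some eigenvarieties of arbitrary rank}
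\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the eigenvariety of a definite unitary group of any rank, localized at an absolutely irreducible mod $p$ Galois representation, has only finitely many irreducible components when $p$ is odd and totally split. This answers a question of Coleman and Mazur for these eigenvarieties. More precisely, every component contains a point whose slope is bounded independently of the tame level and of the residual representation. No genericity hypothesis at $p$ is needed.
\end{abstract}

\section{Introduction}

Let $p$ be an odd prime, $v$ the $p$-adic valuation with $v(p) = 1$, and $n \geq 2$. Let $F$ be a CM field of degree $2d$ in which $p$ splits completely, and let $G$ be a unitary group in $n$ variables for $F/F^+$ which is compact at infinity. Choose a tame level and an absolutely irreducible automorphic representation $\bar\rho : G_F \to \GL_n(\overline{\mathbb{F}}_p)$. The finite slope eigenforms on $G$ lifting $\bar\rho$ are parametrized by the eigenvariety $\cE(\bar\rho)$, for which we use the setting of \cite[\S 3.1]{BHS2}.

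Choose a place of $F$ above each of the $d$ places $\tau \mid p$ of $F^+$. A point of $\cE(\bar\rho)$ consists of a lift $\rho$ of $\bar\rho$ and characters $\delta_{\tau,1}, \ldots, \delta_{\tau,n}$ of $\Qp^\times$. We normalize these so that, at most points, they are the parameters of a triangulation of the local representation $\rho_\tau$. The \emph{weight} of the point is the restriction of the $\delta_{\tau,i}$ to $\Zp^\times$, and its \emph{slope} is $\sum_\tau \sum_{i < n} v(\delta_{\tau,1}(p) \cdots \delta_{\tau,i}(p))$.

In \cite{CM}, Coleman and Mazur asked whether the eigencurve has finitely or infinitely many irreducible components. The question makes sense for any eigenvariety, and is recorded as open in that generality in the introduction of \cite{Hat}. Hattori and Newton \cite{HN} studied the components of finite degree of the eigencurve. Liu, Truong, Xiao and Zhao \cite[\S 9]{LTXZ} proved finiteness for the part of the spectral curve where $\bar\rho$ is reducible and very generic at $p$. They deduced this from their proof of the ghost conjecture of \cite{BP}, which Wang \cite{Wan} has since extended to non-generic cases. This method depends on an explicit power series for $\GL_2$. For $n \geq 3$ there are bounds on Newton polygons due to Chenevier \cite{Che} and Ye \cite{Ye}, but we know of no earlier finiteness result.

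The aim of this paper is to answer the question for $\cE(\bar\rho)$ in every rank.

\begin{theorem}\label{intro}
The eigenvariety $\cE(\bar\rho)$ has finitely many irreducible components. Moreover, there is a constant $N_0$, depending only on $n$, $d$ and $p$, such that every irreducible component contains a point of slope at most $N_0$ at which $v(\delta_{\tau,i}(1+p) - 1) \geq 1$ for all $\tau$ and $i$.
\end{theorem}

The proof uses only the local Galois representations and the fact that $\cE(\bar\rho)$ is finite over a Fredholm hypersurface. We outline it for $d = 1$. Suppose that the least slope $N$ on some component is very large, and let $\nu = (v(\delta_i(p)))_i$ at a point of nearly least slope. We look at weights very close to an integral weight $\lambda$, chosen so that the entries of $x = \nu - \lambda$ are decreasing and small compared with $N$. Reordering the entries of $x$ would then lower the slope.

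In Section~\ref{descent}, we descend the $(\varphi,\Gamma)$-modules to one fixed annulus, with bounds that do not depend on the point. This is the decompletion argument of Cherbonnier and Colmez \cite{CC}, made uniform by the triangulation. Berger's connection \cite{Ber} then gives a differential module on an annulus with a single singular point.

In Section~\ref{towards}, we attach real exponents $m_1 \geq \cdots \geq m_n$ to this module. We use the bounds of Dwork and Robba \cite{DR}, and the rotations by $p$-power roots of unity from the theory of $p$-adic exponents \cite{ChM, Dwo}. The main local result is Proposition~\ref{three}. It says that if the exponents match $x$ in the given order, then $-\lambda_i \leq \frac{p+1}{p-1}\max_j |x_j| + o(N)$. For $n = 2$, the constant is the one in the gap between the slopes $k/(p+1)$ and $pk/(p+1)$ observed by Gouv\^ea \cite{Gou}.

In Section~\ref{answer}, we choose $\lambda$, and use the maximum principle to show that the exponents do match $x$, since otherwise the component would contain a point of smaller slope. It follows that $\nu = x + \lambda$ is small compared with $N$, a contradiction.

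\section{Preliminaries}

Rigid spaces are defined over a finite extension $E$ of $\Qp$, which we enlarge when needed, and points are classical points. \emph{All implied constants depend only on $n$, $d$ and $p$.} The letter $N$ denotes a real number which is sufficiently large in terms of $n$, $d$ and $p$, and
\[
K = \lfloor N^{1/10} \rfloor .
\]
For a vector $x$ and $S \subset \{1, \ldots, n\}$, put $x_S = \sum_{j \in S} x_j$. Write $[i] = \{1, \ldots, i\}$.

Let $\cW$ be a connected component of the space of characters $(\delta_{\tau,i})$ of $(\Zp^\times)^{nd}$. It is the open unit polydisc with coordinates $T_{\tau,i} = \delta_{\tau,i}(1+p) - 1$. Put $\kappa_{\tau,i} = \log(1 + T_{\tau,i})/\log(1+p)$. A weight, or a point lying over it, is \emph{good} if $\kappa_{\tau,i} - \kappa_{\tau,j} \notin \bZ$ for all $\tau$ and all $i \neq j$.

\begin{definition}
A \emph{trianguline family} is a non-empty reduced rigid space $\cZ$ of pure dimension $nd$, together with $d$ continuous representations $\rho_\tau : G_{\Qp} \to \GL_n(\cO(\cZ)^{\leq 1})$ and continuous characters $\delta_{\tau,i} : \Qp^\times \to \cO(\cZ)^\times$ with weights in $\cW$, satisfying the two conditions below. For a vector $a = (a_{\tau,i})_{i<n}$ of positive integers, put
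\[
U^a = \prod_\tau \prod_{i<n} \big(\delta_{\tau,1}(p) \cdots \delta_{\tau,i}(p)\big)^{a_{\tau,i}}, \qquad U = U^{\mathbf 1}, \qquad \mathbf 1 = (1, \ldots, 1).
\]
\begin{itemize}
\item[(T)] At each good point, $D_{\mathrm{rig}}(\rho_\tau)$ has a triangulation with parameters $\delta_{\tau,1}, \ldots, \delta_{\tau,n}$.
\item[(F)] The map $\cZ \to \cW \times \mathbb{A}^1$ given by the weight and $1/U$ is finite.
\end{itemize}
\end{definition}

\begin{lemma}\label{eigen}
Every irreducible component of $\cE(\bar\rho)$ is a trianguline family.
\end{lemma}
\begin{proof}
The $\rho_\tau$ come from the universal deformation of $\bar\rho$. The eigenvariety has pure dimension $nd$, and is finite over the Fredholm hypersurface of the operator given by $\mathrm{diag}(p^{n-1}, \ldots, p, 1)$ at each $\tau$; see \cite[\S 4.2]{Eme}, \cite[\S 3.3]{BHS1} and \cite[\S 3.1]{BHS2}. This operator acts by a constant times $U$, which gives (F).

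Each pair $(\rho_\tau, \delta_\tau)$ lies on the trianguline variety \cite[\S 3.1]{BHS2}. So the Sen weights of $\rho_\tau$ are the $\kappa_{\tau,i}$ \cite[Proposition 2.9]{BHS1}, and $\rho_\tau$ has a triangulation whose parameters differ from the $\delta_{\tau,i}$ by algebraic characters \cite[Theorem 6.3.13]{KPX}. At a good point, comparing Sen weights shows that these algebraic characters are trivial.
\end{proof}

Fix a trianguline family $\cZ$, and put $\nu_{\tau,i} = v(\delta_{\tau,i}(p))$. Since $1/U$ has no zeros, (F) shows that the fibres of $\cZ \to \cW$ are discrete. So the points that are not good lie in a countable union of nowhere dense analytic subsets. By Baire's theorem, every non-empty affinoid subdomain contains a good point. In particular, supremum norms can be computed on good points. Since submodules of an \'etale $\varphi$-module have non-negative degree \cite{Ked}, we have
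\begin{equation}\label{positive}
\nu_{\tau,[i]} \geq 0, \qquad \nu_{\tau,[n]} = 0
\end{equation}
at good points, and hence everywhere.

We need the following form of the maximum principle.

\begin{lemma}\label{max}
Let $P \subset \cW$ be a closed polydisc, $H$ an integer, and $Y$ the part of $\cZ$ over $P$ where $v(U^a) \leq H$. Then $Y$ is an affinoid, finite over $P \times \{v(X) \geq -H\}$ via $X = 1/U^a$. Suppose $Y$ is non-empty, and let $C$ be a proper closed subset of the reduction $\tilde P$. Then each $f \in \cO(Y)$ attains its maximum at a point where either $v(U^a) = H$ or the weight reduces outside $C$.
\end{lemma}
\begin{proof}
By \eqref{positive}, $v(U) \leq v(U^a)$. So $Y$ is a Weierstrass domain in the affinoid $v(U) \leq H+1$ over $P$. Therefore the weight, $p^H/U^a$ and $p^{H+1}/U$ define a finite map from $Y$ to the product of $P$ and two unit discs. The last function reduces to zero. A map of affinoids is finite if and only if its reduction is \cite[6.3.5]{BGR}, so this function may be dropped.

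Scale $f \neq 0$ to have norm one. The locus $\tilde f \neq 0$ in $\tilde Y$ is non-empty of dimension $nd$. If the reduction of $p^H/U^a$ vanishes on this locus, then the locus is quasi-finite over $\tilde P$, so its image is not contained in $C$.
\end{proof}

Let $\Lambda$ be the set of $\lambda \in \bZ^{nd}$ whose algebraic character lies in $\cW$. It is a coset of $(p-1)\bZ^{nd}$. For $\lambda \in \Lambda$ and rational $h > -1$, let $P(\lambda,h)$ be the polydisc $v(T - T(\lambda)) \geq h+1$. For $h \geq 0$ it is identified with the polydisc $v(\epsilon) \geq h$, where
\[
\epsilon = \kappa - \lambda .
\]
The polydisc $P_0 = P(\lambda,0)$ does not depend on $\lambda$. For an integer $h \geq 0$, a point over $P(\lambda,h)$ is \emph{general over $P(\lambda,h)$} if no $(\epsilon_{\tau,i} - \epsilon_{\tau,j})/p^h$ with $i \neq j$ reduces to an element of $\Fp$. Then $v(\epsilon_{\tau,i} - \epsilon_{\tau,j} + c) \leq h$ for all $c \in \Qp$. In particular, the point is good.

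Let $\slp_a(\lambda,h)$ be the minimum of $v(U^a)$ over $P(\lambda,h)$.

\begin{lemma}\label{average}
The function $h \mapsto \slp_a(\lambda,h)$ is finite, non-decreasing and concave. For an integer $h \geq 1$, the mean of $\slp_a(\lambda,h) - \slp_a(\lambda,h-1)$ over $\lambda \in \Lambda$ modulo $p^h$ is at most $p^{-h}\,\slp_a(\lambda,0)$.
\end{lemma}
\begin{proof}
Take $P$ and $H$ large in Lemma~\ref{max}. The image of $Y$ is a hypersurface missing $X = 0$. Tate algebras are factorial, so it has an equation $1 + \sum_{j \geq 1} c_j X^j$. By the theory of Newton polygons,
\[
\min(H, \slp_a(\lambda,h)) = \min\big(H, \min_j v_{\lambda,h}(c_j)/j\big),
\]
where $v_{\lambda,h}$ is the Gauss valuation of $P(\lambda,h) \subset P$. Letting $P$ and $H$ grow, we see that $\slp_a$ is concave in $h$. It is non-decreasing, and finite for $h$ near $-1$, so it is finite everywhere.

Let $\Delta_h(\lambda)$ be the difference in the statement, and let $\Delta_0(\lambda) = \slp_a(\lambda,0)$. As $\slp_a$ is concave and non-negative, its left derivative at an integer $h \geq 0$ is at most $\Delta_h(\lambda)$. Choose $j$ attaining the minimum at $(\lambda,h)$, and let the polynomial $\tilde c$ be the normalized reduction of $c_j$ on $P(\lambda,h)$. The left derivative of $v_{\lambda,h}(c_j)$ is $\deg \tilde c$, so $\deg \tilde c \leq j\Delta_h(\lambda)$.

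The lifts $\lambda'$ modulo $p^{h+1}$ of $\lambda$ modulo $p^h$ correspond to the points of $\Fp^{nd}$, and $j\Delta_{h+1}(\lambda')$ is at most the multiplicity of $\tilde c$ at the corresponding point. The mean multiplicity of a non-zero polynomial on $\Fp^{nd}$ is at most its degree divided by $p$; this is the Schwartz--Zippel lemma with multiplicities \cite{DKSS}. So the mean of $\Delta_{h+1}(\lambda')$ is at most $\Delta_h(\lambda)/p$. Now use induction.
\end{proof}

Finally, we prove two estimates for differential modules. The first is an easy case of the Dwork--Robba bound. The second follows Artin's proof of the independence of characters.

\begin{lemma}\label{diff}
Let $\cH$ be the completion of $E(y)$ for a Gauss valuation centred at $0$, and let $\theta = y\,d/dy$. Let $M$ be a valued $\cH$-vector space of dimension $O(1)$ with a connection $\theta$ such that $v(\theta\xi) \geq v(\xi) - O(1)$.
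\begin{enumerate}
\item If the matrix of $\theta$ in some basis is triangular, with diagonal entries of valuation at least $K$, then $v\big(\binom{\theta}{k}\xi\big) \geq v(\xi) - O(\log N) - k/N^5$ for all $k \geq 0$.
\item Let $w_i$ be a basis with $\theta w_i = \alpha_i w_i$ and $\alpha_i \in \cO_E$. Suppose that $v(\alpha_i - \alpha_j + l) \leq h$ for all $i \neq j$ and $l \in \bZ$, where $h \geq 1$. Then $v(\sum g_i w_i) = \min v(g_i w_i) + O(h)$ for all $g_i \in \cH$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) After a unipotent change of basis and scaling by powers of $p$, the basis $f$ is orthonormal up to $O(1)$. Then the upper triangular matrix $A$ of $\theta$ has valuation at least $-O(1)$. Put $\mathcal{T} = \sum_k u^k \binom{\theta}{k}$. This map is multiplicative, and $\binom{\theta}{k}$ has norm at most one on $\cH$. So it suffices to bound the matrix $S(u)$ defined by $\mathcal{T}(f) = fS$ on the disc $v(u) \geq N^{-5}$.

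We have $S(0) = 1$ and $S' = SB$, where $B = \mathcal{T}(A)/(1+u)$. Thus
\[
S_{jj} = \exp \int B_{jj}, \qquad S_{ij} = S_{jj} \int S_{jj}^{-1} \sum_{l<j} S_{il} B_{lj} \quad (i<j).
\]
If we shrink the disc by $N^{-5}/\dim M$ at each integration, then each integration loses $O(\log N)$ in valuation. Since $K$ is much larger than $\log N$, the $S_{jj}$ are units congruent to $1$. The bound follows by induction on $j-i$.

(2) For $\alpha = \alpha_i - \alpha_j$ with $i \neq j$, we have $v((\theta + \alpha)g) \leq v(g) + h$. This is clear for Laurent series. It follows for rational functions by continuity in the radius, and then for $g \in \cH$ by density. Now use induction on the number of non-zero terms of $\xi = \sum g_i w_i$. We may assume $g_1 = 1$. The induction hypothesis for $(\theta - \alpha_1)\xi$ gives $v(g_i w_i) \geq v(\xi) - O(h)$ for $i > 1$. The same bound for $i = 1$ follows by subtraction.
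\end{proof}

\section{Descending to a fixed annulus}\label{descent}

In this section and the next, we fix $\tau$ and drop it from the notation. Identify $\Gamma$ with $\Zp^\times$, and let $\Delta$ be its torsion subgroup. Let $X$ be the usual variable of the Robba ring, $t = \log(1+X)$, $\gamma = 1+p \in \Gamma$, and $\nabla = \log\gamma/\log(1+p)$. On functions, $\nabla = t\,d/dt$. Let $Z = X + \cdots \in \Zp[[X]]$ be the Lubin--Tate coordinate with $\varphi(Z) = Z^p + pZ$. The group $\Delta$ acts on $Z$ by the Teichm\"uller character.

We say that something is \emph{bounded} if its valuation is at least $-O(1)$. A \emph{frame} of a vector bundle $D$ on an annulus is a finite family of sections $b_\alpha \in D$ and $b_\alpha^* \in D^*$ such that $\sum b_\alpha \otimes b_\alpha^* = \mathrm{id}$ and all the $\pr{b_\beta^*}{b_\alpha}$ are bounded. The number of sections is not restricted. A frame extends any Gauss valuation to $D$ and $D^*$ by
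\[
v(\xi) = \min_\alpha v(\pr{b_\alpha^*}{\xi}), \qquad v(\xi^*) = \min_\alpha v(\pr{\xi^*}{b_\alpha}).
\]
These two valuations are dual to each other up to $O(1)$. As for functions, the valuation of an analytic section is concave in the logarithm of the radius. Wedge products of the $b_\alpha$ and of the $b_\alpha^*$ give frames of the exterior powers.

Put $I = \big[\frac{1}{p^2(p-1)}, \frac{3}{2(p-1)}\big] \subset (0,1)$.

\begin{proposition}\label{frames}
Let $Y \subset \cZ$ be an affinoid subdomain over $P_0$. For each good $z \in Y$, there is a framed bundle $D_z$ of rank $n$ on the annulus $v(X) \in I$, with commuting semilinear actions of $\Gamma$ and $\varphi$. Here $\varphi$ takes sections on $v(X) \in I'$ to sections on $v(X) \in I'/p$ whenever both intervals lie in $I$. The following hold, with constants independent of $Y$ and $z$.
\begin{enumerate}
\item $D_z$ has a stable full flag. Its $i$-th graded piece has a basis $e_i$ on which $\varphi$ acts by $\delta_i(p)$ and $\Gamma$ acts by $\delta_i$.
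\item The frame is fixed by $\Delta$, the functions $\pr{b_\beta^*}{\nabla b_\alpha}$ are bounded, and the valuation of $\varphi\xi$ at $v(X) = s/p$ equals that of $\xi$ at $v(X) = s$ up to $O(1)$.
\item The functions $\pr{b_\beta^*}{b_\alpha}$ and $\pr{b_\beta^*}{\nabla b_\alpha}$ are the specializations of analytic functions on the product of $Y$ and the annulus.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: a frame near the boundary.} We use \cite[Proposition 4.2.8 and Th\'eor\`eme 4.2.9]{BC}. For some finite Galois extension $L/\Qp$, the overconvergent $(\varphi,\Gamma)$-module of $\rho|_{G_L}$ over $Y$ has a basis $d_i$ which is also a basis of $(\cO(Y)^\circ \widehat\otimes \widetilde{\mathbf A}^{\dagger,s})^n$ for large $s$. The module of $\rho$ is obtained from it by Galois descent, compatibly with specialization. In particular, the matrices of $\varphi$ and of the Galois action in this basis are integral near the boundary, as are their inverses.

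The extension $\mathbf A_L^\dagger/\mathbf A_{\Qp}^\dagger$ is finite \'etale and Galois. Choose trace-dual bases $u_j$, $u_j^*$ and an element $c$ of trace one. These elements and their conjugates have valuation at least $-1$ near the boundary. Therefore
\[
\Tr(c u_j d_i), \qquad \Tr(u_j^* d_i^*)
\]
is a frame of $D_{\mathrm{rig}}(\rho)$ on $0 < v(X) \leq r_0$, for some small $r_0$ depending on $Y$. It is analytic on $Y$, and $\varphi$ and $\Gamma$ preserve its valuations up to $O(1)$.

At a good point, the triangulation is defined on this whole annulus. Indeed, an eigenvector $\xi$ of $\varphi$ is a multiple of $\psi(\xi)$, where $\psi$ is the usual left inverse of $\varphi$, so it converges there. Any zero of $\xi$ would give zeros arbitrarily near the boundary. Now pass to the quotient and repeat.

\emph{Step 2: descent at a good point.} Choose $k$ with $I/p^k \subset (0,r_0]$. Let $\cR_j$ be the ring of functions on $v(X) \in I/p^j$, viewed inside $\cR_k$ through $\varphi^{k-j}$. Let $D'$ be the module of Step 1 at $z$, over $\cR_k$. The elements $(1+X)^m$ with $0 \leq m < p^k$ form a basis of $\cR_k$ over $\cR_0$. At each radius this basis is orthonormal up to a factor $p$, since the same is true of the $X^m$. Grouping its elements gives a $\gamma$-stable decomposition
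\[
\cR_k = \cR_0 \oplus \bigoplus_{j=1}^{k} \bigoplus_{a=1}^{p-1} \cR_{j,a}, \qquad \cR_{j,a} = (1+X)^{ap^{k-j}} \cR_{j-1}.
\]

Let $c \equiv 1 \bmod p$. On functions at a radius $v(X) = s' < 1$, the operator $c\gamma - 1$ raises valuations by at least $\min(1,(p-1)s') > s'$. Identify $\cR_{j,a}$ with the ring of functions on $v(X) \in I/p^{j-1}$. Then $c\gamma - 1$ acts on it by
\begin{equation}\label{leading}
g \longmapsto c(1+X)^a \gamma(g) - g = aXg + (\text{terms of larger valuation}).
\end{equation}
So $c\gamma - 1$ is invertible on each $\cR_{j,a}$, and its inverse has norm at most $p$.

Choose a basis of $D'$ lifting the $e_i$. The matrix of $\gamma$ is upper triangular, with constant diagonal entries congruent to $1$ modulo $p$. By \eqref{leading}, unipotent changes of basis put its entries in $\cR_0$, one superdiagonal at a time. Let $D_z$ be the $\cR_0$-span of the new basis. Let $\pi : D' \to D_z$ be the projection killing the $D_z \otimes \cR_{j,a}$.

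Complete at the Gauss valuation $v(X) = s/p^k$, where $s \in I$. By \eqref{leading} and triangularity, the completion of $D_z$ consists exactly of the $\xi$ with
\[
v((\gamma-1)^m \xi) - ms \longrightarrow \infty \qquad (m \to \infty).
\]
So $D_z$ is stable under $\varphi$ and $\Gamma$, and (1) holds. This description also shows that we get the same completion if we perform the descent over the completed field. There we may start with a basis which lifts constant multiples of the $e_i$ and is orthonormal up to $O(1)$. All the changes of basis are then bounded. Thus the completion of $D_z$ has a basis, adapted to the flag, which is orthonormal up to $O(1)$ in the completion of $D'$. Hence $\pi$ is bounded, and so is its analogue for the dual.

\emph{Step 3: the new frame.} Let $b, b^*$ run through the frame of Step 1. The sections
\[
\pi((1+X)^m b), \qquad \pi((1+X)^{-m} b^*), \qquad 0 \leq m < p^k,
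\]
form a frame of $D_z$, because $\sum_m \pi((1+X)^m g)\,\pi((1+X)^{-m} g') = \pi(gg')$ for $g, g' \in \cR_k$. Next, replace each pair $b, b^*$ in this frame by the $\Delta$-averages of $Z^j b$ and $Z^{-j} b^*$ for $0 \leq j \leq p-2$. The result is a frame fixed by $\Delta$. Its members are bounded, so its valuations agree with those of Step 1 up to $O(1)$.

In the basis at the end of Step 2, the operator $\gamma - 1$ on $D_z$ is bounded and triangular, and its diagonal entries raise valuations by at least $p^{-2}$. So the series for $\nabla$ converges uniformly in $z$ and is bounded. This proves (2).

\emph{Step 4: analyticity.} Put $\Theta_j = \varphi^{k-j+1}(X)^{-1}(\gamma-1)$. By \eqref{leading} and the bounded bases of Step 2, the powers of $\Theta_j - a$ tend to zero on $D_z \otimes \cR_{j,a}$, and the powers of $\Theta_j$ tend to zero on $D_z \otimes \cR_{j-1}$. The convergence is uniform in $z$ and in the radius. So the projection $D_z \otimes \cR_j \to D_z \otimes \cR_{j-1}$ is the uniform limit of $(1 - \Theta_j^{p-1})^{p^m}$ as $m \to \infty$.

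The operators $\Theta_j$ are defined over all of $Y$, and supremum norms on $Y$ can be computed on good points. Taking $j = k, \ldots, 1$ in turn, we see that $\pi$ and $\nabla\pi$ take analytic families of sections to analytic families. This proves (3).
\end{proof}

\section{Towards bounding the slopes}\label{towards}

Put $y = -Z^{p-1}/p$ and $\ell = (p-1)/p$. Then $M = D_z^\Delta$ is a framed bundle on the annulus $-1 + p^{-2} \leq v(y) \leq 1/2$. Write $v_\sigma$ for the Gauss valuation at $v(y) = \sigma$. Proposition~\ref{frames} gives
\begin{equation}\label{frob}
v_\sigma(\varphi\xi) = v_{p\sigma + p - 1}(\xi) + O(1).
\end{equation}
We have $\varphi(y) = p^{p-1} y(1-y)^{p-1}$ and
\[
t = Zq, \qquad q = \prod_{k \geq 0} (1 - \varphi^k(y)).
\]
On $v(y) > -\ell$, the only zero of $q$ is the simple zero at $y = 1$. Put $\theta = y\,d/dy$ and $\omega = \theta t/t$. Then $v_\sigma(\omega) \geq 0$, with equality for $\sigma > 0$. We let $\theta$ act on $M$ as $\omega\nabla$. This connection is bounded for each $v_\sigma$ and has a simple pole at $y = 1$.

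From now on, $z$ is a good point over $P(\lambda,K)$, where $\lambda \in \Lambda$. Put
\[
x_i = \nu_i - \lambda_i, \qquad \tilde e_i = t^{-\lambda_i} e_i, \qquad \be_i = \tilde e_1 \wedge \cdots \wedge \tilde e_i .
\]
The $\tilde e_i$ are fixed by $\Delta$ and satisfy $\theta\tilde e_i = \epsilon_i\omega\tilde e_i$ in the graded pieces. So Lemma~\ref{diff}(1) applies to $M$, to its exterior powers and to their duals. The $\be_i$ are meromorphic sections of $\bigwedge^i M$.

Choose $e$ with $N^3 \leq p^e < pN^3$. For $\zeta \in \mu_{p^e}$ and $j \in \bZ$, put
\[
[\zeta] = \sum_{k \geq 0} (\zeta-1)^k \binom{\theta}{k}, \qquad \Pi_j = p^{-e} \sum_{\zeta} \zeta^{-j} [\zeta].
\]
By Lemma~\ref{diff}(1), these series converge uniformly in $z$, and
\begin{equation}\label{proj}
v_\sigma(\Pi_j \xi) \geq v_\sigma(\xi) - O(\log N) \qquad (-\ell < \sigma < 0).
\end{equation}

In the rest of this section we assume that $\nu = O(N)$ and $\lambda = O(N)$.

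\begin{lemma}\label{lipschitz}
The function $v_\sigma(\be_i)$ has slopes $O(N)$ on $[-\ell, 1/4]$, and $v_0(\be_i) - v_{-\ell}(\be_i) = x_{[i]} + O(1)$.
\end{lemma}
\begin{proof}
The second claim follows from \eqref{frob}. For the first, it suffices to treat the function $g(s) = v_{s-1}(e_1 \wedge \cdots \wedge e_i)$ on $[1/p, 5/4]$. It is concave on $[p^{-2}, 3/2]$, and $g(ps) - g(s) = \nu_{[i]} + O(1)$. Its slopes on $[1/p,5/4]$ are at most its mean slope on $[p^{-2},p^{-1}]$, which is $O(N)$. They are at least
\[
4\big(g(3/2) - g(5/4)\big) = 4\Big(g\big(\tfrac{3}{2p}\big) - g\big(\tfrac{5}{4p}\big)\Big) + O(1).
\]
Finally, the mean slope on $[\frac{5}{4p},\frac{3}{2p}]$ is at least the mean slope on $[\frac{5}{4p},\frac54]$, which is $O(N)$.
\end{proof}

Put $J = [-\ell + \frac1N, -\frac1N]$ and $J^+ = [-\ell + \frac1{2N}, -\frac1{2N}]$. The error in the second part of the next lemma does not grow with $h$; this is essential later.

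\begin{lemma}\label{exponents}
Let $z$ be general over $P(\lambda,h)$, where $K \leq h \leq K^5$.
\begin{enumerate}
\item Over $J^+$, the bundle $M$ has a basis $w_i$ adapted to the flag with $\theta w_i = (\epsilon_i/\ell) w_i$. For some $c_i \in \mathbb{R}$, all $\sigma \in J^+$ and all functions $g_i$,
\[
v_\sigma\Big(\sum g_i w_i\Big) = \min_i \big(v_\sigma(g_i) + c_i + x_i\sigma/\ell\big) + O(h).
\]
\item The $E$-span $W$ of the $w_i$ has a basis $w_i'$ such that, for some $c_i' \in \mathbb{R}$, some real numbers $m_1 \geq \cdots \geq m_n$, and all $\sigma \in J$,
\[
v_\sigma\Big(\sum g_i w_i'\Big) = \min_i \big(v_\sigma(g_i) + c_i' + m_i\sigma\big) + O(K).
\]
\item We have $\ell\max|m_i| \leq \max|x_i| + O(h)$. Also $x_{[i]} \leq \ell m_{[i]} + O(K)$, and $x_{[n]} = \ell m_{[n]} + O(K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $q_0 = -q/y$. Over $J^+$ we have $v(q_0 - 1) \geq 1/(2N)$, so $v(\log q_0) \geq -O(\log N)$. Hence $q_0^{-\epsilon_i} = \exp(-\epsilon_i\log q_0)$ is congruent to $1$ modulo $p^{h - O(\log N)}$. Since $\omega = 1/\ell + \theta\log q_0$, the element $q_0^{-\epsilon_i}\tilde e_i$ has eigenvalue $\epsilon_i/\ell$. For $i \neq j$, the operator $\theta + (\epsilon_i - \epsilon_j)/\ell$ is bijective on the functions on this annulus. So these elements lift to eigenvectors $w_i$.

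By Lemma~\ref{diff}(2), the $w_i$ are orthogonal up to $O(h)$. Thus the concave functions $v_\sigma(w_i)$ and $v_\sigma(w_i^*)$ have sum $O(h)$, and so both are affine up to $O(h)$. The slopes are given by Lemma~\ref{lipschitz}, because $\sum_{j \leq i} v_\sigma(w_j) = v_\sigma(\be_i) + O(h)$.

(2) Expand a member of the frame as $b = \sum_l y^l b_l$, where $b_l = \sum_i \beta_{l,i} w_i \in W$. Using (1) at the two ends of $J^+$, we get
\begin{equation}\label{decay}
v_\sigma(\beta_{l,i}\, y^l w_i) \geq |l + x_i/\ell| \cdot \mathrm{dist}(\sigma, \partial J^+) - O(h).
\end{equation}
So $v_\sigma(y^l b_l) \geq 0$ for $\sigma \in J$ and $|l| \geq N^2$.

We have $[\zeta] w_i = \exp((\epsilon_i/\ell)\log\zeta)\, w_i = w_i$. Therefore $\Pi_j b$ is the sum of the $y^l b_l$ with $l \equiv j \bmod p^e$. At most one of these $l$ has $|l| < N^2$. By \eqref{proj}, it follows that $v_\sigma(y^l b_l) \geq -O(K)$ for all $l$ and all $\sigma \in J$.

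Choose a basis $w_i'$ of the $E$-vector space $W$ which is orthogonal for the valuations at both ends of $J$. Let $L_i(\sigma) = c_i' + m_i\sigma$ agree with $v_\sigma(w_i')$ at both ends, and order the basis so that the $m_i$ decrease. The bound just proved gives $v_\sigma(w_i'^*) \geq -L_i(\sigma) - O(K)$ at both ends. By concavity, this inequality and $v_\sigma(w_i') \geq L_i(\sigma)$ hold on all of $J$. Together they give (2).

(3) For the first claim, apply (1) to $w_i'$. For the others, note that $w_1 \wedge \cdots \wedge w_i$ lies in $\bigwedge^i W$ and has valuation $v_\sigma(\be_i)$. By (2), this valuation is, up to $O(K)$, a minimum of affine functions with slopes $m_S$, $|S| = i$. Now use Lemma~\ref{lipschitz}.
\end{proof}

We can now prove the main local result.

\begin{proposition}\label{three}
Let $z$ be general over $P(\lambda,K^5)$. Suppose that $x_i - x_{i+1} \geq K^5$ for $i<n$, and that $x_{[i]} = \ell m_{[i]} + O(K^3)$ for all $i$. Then, for all $i$,
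\[
-\lambda_i \leq \frac{p+1}{p-1}\max_j |x_j| + O(N/K).
\]
\end{proposition}
\begin{proof}
Call a function, section or matrix \emph{moderate} on a region if its valuation there is at least $-O(K^3)$. Call it \emph{negligible} if its valuation is at least $K^5 - O(K^3)$, and write $\equiv$ for equality up to negligible terms. A basis is moderate if it and its dual basis consist of moderate sections. Put $r = K^2/N$ and
\[
\cP(r) = \{\, |v(y)| \leq r, \ v(y-1) \leq r \,\}.
\]
This is the projective line with three open discs removed, around $0$, $1$ and $\infty$. We will construct an almost horizontal section on $\cP(r)$ and count its zeros.

\emph{Step 1: $W$ has a basis $\tilde w_j$, adapted to the flag, which is moderate and satisfies $\theta\tilde w_j \equiv 0$ on $-r \leq v(y) \leq -1/N$.}

Choose bases $f^{(1)}$ and $f^{(2)}$ of $W$ adapted to the flag, which are orthogonal, with valuations in $[0,1)$, at the left and right ends of $J$ respectively. Write $f^{(1)} = f^{(2)} g$, with $g$ upper triangular. The elementary divisors of $g$ have valuations $\ell m_j + O(K)$. By Lemmas~\ref{lipschitz} and \ref{exponents}(2), $v(g_{jj}) = x_j + O(K)$, and by hypothesis this is $\ell m_j + O(K^3)$.

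For $i<j$, the product $g_{ij}\, g_{j+1,j+1} \cdots g_{nn}$ is a minor of $g$ of size $n-j+1$. So its valuation is at least $\ell(m_j + \cdots + m_n) - O(K)$, and hence $g_{ij}/g_{jj}$ is moderate. Thus $\tilde w_j = f_j^{(1)}/g_{jj}$ is a moderate basis at $v(y) = -1/N$. By Lemma~\ref{exponents}, it remains so on the stated annulus, since $Nr = K^2$.

The matrix of $\theta$ in the basis $f^{(1)}$ is constant, bounded and upper triangular, with negligible diagonal. Passing to $\tilde w$ multiplies its $(i,j)$ entry by $g_{ii}/g_{jj}$. This is negligible for $i<j$, because $x_i - x_j \geq K^5$.

\emph{Step 2: on $\cP(2^n r)$, the bundle $M$ has a moderate basis $f_i$ lifting the $\tilde e_i$.}

Scale the $e_i$ so that $v_0(\be_i) = O(1)$. Suppose a section is moderate for $v_\sigma$ whenever $|\sigma| \leq 2^n r$, and that its only singularity there is a pole of order $O(N)$ at $y = 1$. Then it is moderate on $\cP(2^n r)$, by the maximum principle after clearing the pole. By Lemma~\ref{lipschitz}, this applies to $\be_i$.

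We now find a moderate functional $\chi_i$ with $\pr{\chi_i}{\be_i} = 1$. Choose $b^*$ in the frame of $\bigwedge^i M^*$ such that $\beta = \pr{q^{\lambda_{[i]}} b^*}{\be_i}$ has $v_0(\beta) = v_0(\be_i)$. The function $\beta = \sum \beta_l y^l$ is analytic on $|v(y)| \leq 1/4$, and Lemma~\ref{lipschitz} gives $v(\beta_l) \geq |l|/4 - O(N)$. Choose $j$ with $v(\beta_j) = v_0(\beta)$. Then $j = O(N)$. For a suitably large integer $R = O(N)$, put
\[
\phi(T) = \prod_{0 < |l| \leq R} \Big(1 - \frac{T-j}{l}\Big) = \pm\binom{T-j-1}{R}\binom{T-j+R}{R}.
\]
On $|v(y)| \leq 1/8$, the function $\phi(\theta)\beta$ is $\beta_j y^j$ times a unit congruent to $1$. So it has a moderate inverse on $\cP(2^n r)$. Put
\[
\chi_i = \frac{\phi(\theta + \epsilon_{[i]}\omega)\big(q^{\lambda_{[i]}} b^*\big)}{\phi(\theta)\beta}.
\]
Since $\theta\be_i = \epsilon_{[i]}\omega\be_i$, we have $\pr{\chi_i}{\be_i} = 1$. The polynomial $\phi$ is an integral combination of the $\binom{T}{k}$ with $k \leq 2R$. So Lemma~\ref{diff}(1), applied to $\theta + \epsilon_{[i]}\omega$, shows that $\chi_i$ is moderate for the $v_\sigma$ above. Its pole at $y = 1$ has order $O(N)$, so it is moderate on $\cP(2^n r)$.

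Let $f_i$ be the contraction of $\be_i$ with $\chi_{i-1}$, where $\chi_0 = 1$. It is moderate, and lifts $\tilde e_i$ after adjusting its sign. The dual basis is obtained by applying $\chi_n$ to wedge products of the $f_i$, so it is moderate too.

\emph{Step 3: a normal form.}

The connection matrix in the basis $f$ is moderate and upper triangular, with negligible diagonal. Put $u = 1 - 1/y$. By the Mittag-Leffler decomposition, a moderate $1$-form on $\cP(2r')$, with $r' \geq r$, equals $dg + c\,du/u + c'\,dy/y$ on $\cP(r')$, where $g$ and the constants $c$, $c'$ are moderate. Indeed, termwise integration loses only $O(\log N)$. We apply this to one superdiagonal at a time. After a moderate unipotent change of the basis $f$, the connection matrix on $\cP(r)$ is
\[
\equiv A\,\frac{du}{u} + B\,\frac{dy}{y},
\]
where $A$ and $B$ are constant, moderate and strictly upper triangular.

We claim that $B \equiv 0$. On the circle $v(y) = -r$, the function $\log u$ is moderate. In the moderate basis $f e^{-A\log u}$, the matrix of $\theta$ is $\equiv B' = e^{A\log u} B e^{-A\log u}$. Write $\tilde w = f e^{-A\log u} S$. Then $S$ is upper triangular, $S^{\pm 1}$ are moderate, and $\theta S + B'S \equiv 0$ by Step 1. Each $S_{jj}$ is a constant times $q_0^{-\epsilon_j}$, so it is constant up to a negligible term.

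Suppose that the superdiagonals of $B$ below the $k$-th are negligible. Then the $(i,i+k)$ entry of the equation reads
\[
\theta S_{i,i+k} + B_{i,i+k}\, S_{i+k,i+k} \equiv 0 .
\]
Taking constant terms gives $B_{i,i+k} \equiv 0$. The claim follows by induction on $k$.

\emph{Step 4: extending a local solution at $y = 1$.}

Choose a branch of $Z$ on the disc $v(y-1) > 0$. Then $t$ and $u$ are both coordinates on this disc. Write $v'_\sigma$ for the Gauss valuation at $v(y-1) = \sigma$. For $j \neq k$, the operator $\nabla + \kappa_j - \kappa_k$ is bijective on the functions on the disc. So $M$ has a basis $\xi_j$ there with $\nabla\xi_j = \kappa_j\xi_j$. Lemma~\ref{diff}(2), in the coordinate $t$, gives $v'_\sigma(\xi_j) + v'_\sigma(\xi_j^*) = O(K^5)$. Both terms are non-decreasing in $\sigma$, so each varies by $O(K^5)$.

Fix $i$. Let $\xi$ be a constant multiple of $t^{-\lambda_i}\xi_i$ with $v'_{r/2}(\xi) = O(1)$. All slopes of $v'_\sigma(\xi)$ are at least $-\lambda_i$, and $v'_\sigma(\xi) = O(K^5)$ for $0 < \sigma \leq r$. Expand $\xi = f\sum_l c_l u^l$, with $c_l \in E^n$, and restrict to the circle $v(u) = r/2$. There $v(c_l u^l) \geq |l|r/2 - O(K^5)$, so the terms with $|l| > N^2$ are negligible.

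Since $\nabla\xi = \epsilon_i\xi$, Step 3 gives $(l + A)c_l u^l \equiv 0$ on this circle, for all $l$. For $0 < |l| \leq N^2$, the matrix $(l+A)^{-1}$ is moderate. Therefore $\xi \equiv fc_0$ on the circle, and $Ac_0 \equiv 0$.

Put $\Xi = fc_0$. It is defined on all of $\cP(r)$, its valuation is $O(K^3)$ everywhere, and $\theta\Xi \equiv 0$. For $\sigma$ near $r/2$ we have $v'_\sigma(\Xi) = v'_\sigma(\xi)$. By concavity,
\begin{equation}\label{at1}
\text{the slope of $v'_\sigma(\Xi)$ at $0^+$ is at least $-\lambda_i$.}
\end{equation}

\emph{Step 5: the other two directions.}

Put $\mu = \max|m_j|$. Let $J' \subset J$ be an interval of length at least $r/(2p)$. Let $\Xi'$ be a section over $J'$ with $v_\sigma(\Xi') = O(K^3)$ and $\theta\Xi' \equiv 0$. We claim that the mean slope of $v_\sigma(\Xi')$ on the middle half of $J'$ has absolute value at most $\mu + O(N/K)$.

Write $\Xi' = \sum y^l \Xi_l$ with $\Xi_l \in W$. By Lemma~\ref{exponents}(2), each $y^l\Xi_l$ is moderate and each $y^l(l+\theta)\Xi_l$ is negligible. The same lemma shows that the terms with $|l| > N^2$ are negligible on the middle half. For $0 < |l| \leq N^2$, the operator $l + \theta$ on $(W,v_\sigma)$ is bounded, and its determinant has valuation $O(\log N)$. So these terms are negligible as well. Thus $v_\sigma(\Xi') = v_\sigma(\Xi_0)$ on the middle half. The claim follows from Lemma~\ref{exponents}(2), since $K/r = N/K$.

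Apply the claim to $\Xi$ on $[-r,-r/2]$, and to $\varphi\Xi$ on $[-\ell + \frac{r}{2p}, -\ell + \frac rp]$. The second application is allowed by \eqref{frob}, because $\theta\varphi\Xi = \omega\,\varphi(\omega^{-1}\theta\Xi)$. By \eqref{frob} and concavity, the slopes of $v_\sigma(\Xi)$ satisfy
\begin{equation}\label{at0}
\text{slope at } 0^- \ \leq\ \mu + O(N/K), \qquad \text{slope at } 0^+ \ \geq\ -\mu/p - O(N/K).
\end{equation}

Finally, choose $b^*$ in the frame with $v_0(\pr{b^*}{\Xi}) = v_0(\Xi)$. The normalized reduction of $\pr{b^*}{\Xi}$ is a non-zero rational function of $y$ with no poles outside $\{0,1,\infty\}$. By \eqref{at1} and \eqref{at0}, its orders at $1$, $0$ and $\infty$ are at least $-\lambda_i$, $-\mu/p - O(N/K)$ and $-\mu - O(N/K)$. The sum of these three orders is at most $0$. So $-\lambda_i \leq (1 + 1/p)\mu + O(N/K)$, and Lemma~\ref{exponents}(3) completes the proof.
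\end{proof}

\section{Answering the Coleman--Mazur question}\label{answer}

Let $N$ be the least slope of a point of $\cZ$ over $P_0$. It is finite by Lemma~\ref{average}. We assume that $N$ is sufficiently large and derive a contradiction. We restore the index $\tau$, and put $\eta = 1/(30n^3d)$.

We begin by choosing the weight.

\begin{proposition}\label{choice}
There are $\lambda \in \Lambda$ with $\lambda = O(N)$, and a vector $a = O(1)$ of positive integers, such that:
\begin{enumerate}
\item $\slp_a(\lambda,K^5) = O(N)$ and $\slp_a(\lambda,K^5) \leq \slp_a(\lambda,K) + O(K^5)$;
\item at every point over $P(\lambda,K)$ with $v(U^a) \leq \slp_a(\lambda,K) + N^{3/4}$, the vector $x = \nu - \lambda$ satisfies $x_{\tau,i} - x_{\tau,i+1} \geq \eta N$ and $|x_{\tau,i}| \leq 5n\eta N$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $h_0$ with $\sqrt N \leq p^{h_0} < p\sqrt N$. Note that $h_0 \leq K$. Call a class $c$ of $\Lambda$ modulo $p^{h_0}$ \emph{light} if $\slp_{\mathbf 1}(c,h_0) \leq 3N$. By Lemma~\ref{average}, the mean of $\slp_{\mathbf 1}(c,h_0)$ is at most $3N/2$. So at least half of the classes are light.

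Fix a light class $c$. Put $Q = 26nd/\eta$ and $s(a) = \slp_a(c,h_0)$. The function $s$ is concave and non-decreasing in $a$. Let $a$ run through the grid of integer vectors with entries in $[Q,2Q]$, and let $\iota$ be the coordinate vector with index $(\tau,i)$. A point realizing $s(a-\iota)$ has $(Q-1)\nu_{\tau,[i]} \leq 6QN$. Hence $0 \leq s(a) - s(a-\iota) \leq 12N$. So the non-negative numbers $2s(a) - s(a+\iota) - s(a-\iota)$ have sum at most $12N$ along each grid line in the direction $\iota$. By averaging, there is a grid point $a = a(c)$ where they are at most $12ndN/Q$ for every $\iota$.

Consider a point over $P(c,h_0)$ with $v(U^a) \leq s(a) + N/Q$. The inequalities $v(U^{a \pm \iota}) \geq s(a \pm \iota)$ give
\[
s(a+\iota) - s(a) - N/Q \ \leq\ \nu_{\tau,[i]} \ \leq\ s(a) - s(a-\iota) + N/Q .
\]
This interval has length at most $13ndN/Q$. Let $\nu^c = O(N)$ be the value of $\nu$ at one such point. Then all such points satisfy
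\begin{equation}\label{near}
|\nu_{\tau,i} - \nu^c_{\tau,i}| \leq \eta N .
\end{equation}

Let $\Lambda_c$ be the set of $\lambda \in c$ with $|\nu^c_{\tau,i} - \lambda_{\tau,i} - 5(n-i)\eta N| \leq \eta N$ for all $\tau$ and $i$. Choose a half-open cube centred at $0$, of side $(p-1)p^{h_1}$, which contains every $\Lambda_c$ and has $N \leq p^{h_1} = O(N)$. Its points in $\Lambda$ represent each class modulo $p^{h_1}$ once. The proportion of these points lying in some $\Lambda_c$, with $c$ light, is bounded below by a positive constant.

We use Lemma~\ref{average} for $h \leq h_1$ and concavity for $h > h_1$. For each grid point $a$, the mean over the cube of the non-negative quantity $\slp_a(\lambda,K^5) - \slp_a(\lambda,h_0)$ is at most
\[
2QN\big(p^{-h_0} + K^5 p^{-h_1}\big) = O(K^5).
\]
There are $O(1)$ grid points. So, for some light $c$ and some $\lambda \in \Lambda_c$, this quantity is $O(K^5)$ for $a = a(c)$. This gives (1). It also shows that the points in (2) have $v(U^a) \leq s(a) + N/Q$. So (2) follows from \eqref{near} and the definition of $\Lambda_c$.
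\end{proof}

Fix such $\lambda$ and $a$. By Lemma~\ref{max} applied to $U^a$, there is a point $z_0$, general over $P(\lambda,K^5)$, with $v(U^a(z_0)) = \slp_a(\lambda,K^5)$. By \eqref{positive}, $\nu(z_0) = O(N)$. Let $m_{\tau,i}$ be the exponents at $z_0$ given by Lemma~\ref{exponents}. We now check the remaining hypothesis of Proposition~\ref{three}.

\begin{proposition}\label{match}
We have $x_{\tau,[i]}(z_0) = \ell m_{\tau,[i]} + O(K^3)$ for all $\tau$ and $i$.
\end{proposition}
\begin{proof}
The case $i = n$ is part of Lemma~\ref{exponents}(3). Let $Y$ be the affinoid of Lemma~\ref{max} for $P = P(\lambda,K)$ and $H = \lceil N^2 \rceil$. We use the frames given by Proposition~\ref{frames} for this $Y$ throughout, including at $z_0$. Put $\sigma_0 = -\ell/2$.

Fix $\tau$ and $i < n$. We construct a function on $Y$ that detects $m_{\tau,[i]}$. At $z_0$, put $w' = w_1' \wedge \cdots \wedge w_i'$. Up to $O(K)$, the function $v_\sigma(w')$ is affine on $J$ with slope $m_{\tau,[i]}$. Choose $b^*$ in the frame of $\bigwedge^i M^*$, and $j = j_{\tau,i}$, such that the $y^j$-term of $\pr{b^*}{w'}$ has valuation $v_{\sigma_0}(w')$ at $\sigma_0$. The valuation of this term is an affine function of slope $j$, which lies above $v_\sigma(w')$ and meets it at $\sigma_0$. So
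\begin{equation}\label{j}
j_{\tau,i} = m_{\tau,[i]} + O(K).
\end{equation}
The same term occurs in $\pr{\Pi_j b^*}{w'}$. Therefore $v_{\sigma_0}(\Pi_j b^*) \leq 0$ at $z_0$.

By Proposition~\ref{frames}(3) and the uniform convergence of $\Pi_j$, the frame coordinates of $\Pi_j b^*$ are analytic on the product of $Y$ and the circle $v(y) = \sigma_0$. Expand them in a coordinate of norm one on the circle. Let $\Psi_{\tau,i} \in \cO(Y)$ be a coefficient of least valuation at $z_0$. Then
\begin{equation}\label{psi1}
v(\Psi_{\tau,i}(z_0)) \leq 0, \qquad v(\Psi_{\tau,i}) \geq -O(K) \ \text{ on } Y,
\end{equation}
where the second bound comes from \eqref{proj} at the good points.

Suppose next that $z \in Y$ is general over $P(\lambda,K)$ and has $\nu(z) = O(N)$. The estimate \eqref{decay}, with $h = K$, holds equally for $\bigwedge^i M^*$, whose basis vectors $w_S^*$ have slopes $-x_{\tau,S}(z)/\ell$. The operator $\Pi_j$ keeps only the powers $y^l$ with $l \equiv j \bmod p^e$. Among these $l$, the one closest to each $x_{\tau,S}(z)/\ell$ is $j$, since both numbers are $O(N)$. So
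\begin{equation}\label{psi2}
v(\Psi_{\tau,i}(z)) \geq \tfrac14 \min_{|S| = i} \big|j_{\tau,i} - x_{\tau,S}(z)/\ell\big| - O(K).
\end{equation}

Now let $z_1 \in Y$ be a point where $U^a \prod_{\tau,\, i<n} \Psi_{\tau,i}^{K^2}$ attains its maximum. Comparing with $z_0$ gives
\begin{equation}\label{compare}
v(U^a(z_1)) + K^2 \sum_{\tau,i} v(\Psi_{\tau,i}(z_1)) \leq v(U^a(z_0)).
\end{equation}
By \eqref{psi1},
\begin{equation}\label{lower}
v(U^a(z_1)) \leq v(U^a(z_0)) + O(K^3) < H .
\end{equation}
So Lemma~\ref{max} allows us to take $z_1$ general over $P(\lambda,K)$. Also $\nu(z_1) = O(N)$, and Proposition~\ref{choice}(2) applies to $z_1$. In particular, each vector $x_\tau(z_1)$ is decreasing.

On the other hand, $v(U^a(z_1)) \geq \slp_a(\lambda,K) \geq v(U^a(z_0)) - O(K^5)$. By \eqref{compare} and \eqref{psi1}, every $v(\Psi_{\tau,i}(z_1))$ is $O(K^3)$. Then \eqref{j} and \eqref{psi2} give
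\[
\ell m_{\tau,[i]} \leq \max_{|S| = i} x_{\tau,S}(z_1) + O(K^3) = x_{\tau,[i]}(z_1) + O(K^3).
\]
Multiply by $a_{\tau,i}$ and sum. The quantity $\sum a_{\tau,i}\, x_{\tau,[i]}$ differs from $v(U^a)$ by a constant depending only on $a$ and $\lambda$. So \eqref{lower} gives
\[
\sum_{\tau,i} a_{\tau,i}\big(\ell m_{\tau,[i]} - x_{\tau,[i]}(z_0)\big) \leq O(K^3).
\]
Each summand is at least $-O(K)$ by Lemma~\ref{exponents}(3). Hence each is $O(K^3)$.
\end{proof}

\begin{theorem}\label{main}
There is a constant $N_0 = N_0(n,d,p)$ such that every trianguline family has a point over $P_0$ of slope at most $N_0$. In particular, this holds for every irreducible component of $\cE(\bar\rho)$, and there are only finitely many such components.
\end{theorem}
\begin{proof}
Suppose that $N$ is sufficiently large. By Propositions~\ref{choice} and \ref{match}, Proposition~\ref{three} applies to $z_0$ at every $\tau$. Since $(p+1)/(p-1) \leq 2$, it gives $-\lambda_{\tau,i} \leq 10n\eta N + O(N/K)$. Therefore
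\[
\nu_{\tau,i}(z_0) = x_{\tau,i}(z_0) + \lambda_{\tau,i} \geq -15n\eta N - O(N/K).
\]
By \eqref{positive}, $\nu_{\tau,[i]} = -\sum_{j > i} \nu_{\tau,j}$. So the slope of $z_0$ is at most
\[
15n^3d\,\eta N + O(N/K) = N/2 + O(N/K) < N.
\]
But $z_0$ lies over $P_0$, which contradicts the definition of $N$. Thus $N$ is bounded in terms of $n$, $d$ and $p$.

By Lemma~\ref{eigen}, this applies to each irreducible component of $\cE(\bar\rho)$. Take $N_0$ to be an integer. The weight space has finitely many connected components. For each of them, the points of $\cE(\bar\rho)$ over $P_0$ of slope at most $N_0$ form an affinoid. Every irreducible component meets one of these affinoids, and an affinoid meets only finitely many irreducible components. This also proves Theorem~\ref{intro}.
\end{proof}

\begin{remark}
We made no assumption on the restriction of $\bar\rho$ to the decomposition groups at $p$, and no assumption comparing $p$ with $n$. The absolute irreducibility of $\bar\rho$ provides the free Galois-stable lattice used in Proposition~\ref{frames}. The argument does not cover reducible $\bar\rho$, the prime $p = 2$, or primes that are not totally split.
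\end{remark}

\end{document}
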